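\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{es}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{oss}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\pt}{{\rm pt}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[The $qDE$ of a quadric bundle]{Quantum differential equation of a quadric bundle: Clifford summand as a single block, semisimplicity, and Shokurov's conjecture on conic bundles}
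\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{TV,CV} the exponential solutions of the quantum differential equation ($qDE$) of a projective space were matched with exceptional objects of its derived category. For a general variety the exponents have multiplicities, and the corresponding blocks of quantum cohomology are expected to match larger semiorthogonal components. This paper is about the blocks of a quadric bundle $X\to S$.

We show that they are the blocks of $S$, each repeated $\dim X-\dim S$ times, together with a Clifford summand. This parallels Kuznetsov's decomposition of the derived category.

Let $\Delta$ be the discriminant. For a standard quadric bundle with $2K_S+\Delta$ nef, we show that the Clifford summand is a single block: no deformation in big quantum cohomology splits it.

We deduce Shokurov's conjecture: a standard conic bundle over a surface with $|2K_S+\Delta|\neq\emptyset$ is not rational. This completes the rationality criterion for three-dimensional conic bundles, and shows that their quantum cohomology is semisimple exactly when they are rational with $b_3=0$. We also prove that every four-dimensional standard conic bundle with $2K_S+\Delta$ nef is irrational.
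\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $X$ be a smooth complex projective variety, and $H_X$ its even cohomology with complex coefficients. The quantum differential equation ($qDE$) of $X$ is
\begin{equation}\label{qde}
\Big(z\frac{d}{dz}-\frac1z\,E*{}+\mu\Big)I(z)=0 .
\end{equation}
Here $I$ takes values in $H_X$, the operator $E*$ is big quantum multiplication by the Euler vector field, and $\mu$ is the grading operator. At $z=0$ the equation splits formally into summands, one for each eigenvalue $u$ of $E*$, with exponential factor $e^{-u/z}$. For generic values of the parameters, the generalized eigenspaces of $E*$ are the local factors of the quantum cohomology algebra. We call them the \emph{blocks} of $X$, and denote their formal sum by $T(X)$.

The blocks of a projective space have dimension one, and the corresponding solutions are given by exceptional collections, also equivariantly \cite{TV,CV}. Dubrovin's conjecture \cite{Dub,Bay,GGI,CDG} says that all blocks of $X$ have dimension one if and only if $\mathcal D^b(X)$ has a full exceptional collection. More generally, blocks should correspond to components of a semiorthogonal decomposition \cite{SS,KKPY}.

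The difficulty is that blocks depend on Gromov--Witten invariants of all degrees with all insertions. A computation at one point of quantum cohomology can show that two eigenvalues are different. By itself it does not show that two eigenvalues are always equal.

\subsection{}
We consider a quadric bundle $\pi\colon X\to S$ of relative dimension $k\ge1$, with $X$ and $S$ smooth and projective. For flat $\pi$, A.\,Kuznetsov \cite{Kuz1} constructed a semiorthogonal decomposition
\begin{equation}\label{sod}
\mathcal D^b(X)=\big\langle \mathcal D^b(S,\mathcal Cl_0),\ \underbrace{\mathcal D^b(S),\dots,\mathcal D^b(S)}_{k}\big\rangle ,
\end{equation}
where $\mathcal Cl_0$ is the sheaf of even Clifford algebras.

\smallskip
The first result is the counterpart of \eqref{sod} for the $qDE$. Theorem \ref{thmA} says that
\[
T(X)=\Cl(\pi)+k\,T(S),
\]
where $\Cl(\pi)$ is a sum of blocks with nonnegative multiplicities. No positivity is assumed for $X$, for $S$, or for the quadratic form.

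\smallskip
The second result concerns $\Cl(\pi)$. Let $\Delta\subset S$ be the discriminant divisor, and put
\[
\kappa=K_S+\tfrac12\Delta .
\]
We call $\pi$ \emph{standard} if $b_{2d}(X)=b_{2d}(S\times\PP^k)$ for $2d\le k+1$. For $k=1,2$ this means $b_2(X)=b_2(S)+1$. Theorem \ref{thmB} says:

\smallskip
\emph{If $\pi$ is standard and $\kappa$ is nef, then $\Cl(\pi)$ is a single block, and the power of order $\dim S$ of its maximal ideal is nonzero.}

\smallskip\noindent
Thus the Clifford summand behaves like the quantum cohomology of a variety of dimension $\dim S$ with nef canonical class, although $X$ may be a Fano variety.

\smallskip
The third result is on the rationality of conic bundles. Theorems \ref{thmC} and \ref{thmD} say:

\smallskip
\emph{Let $X\to S$ be a standard conic bundle over a surface. If $2K_S+\Delta$ is pseudo-effective, then $X$ is not rational. More precisely, $X$ is rational if and only if $S$ is rational, $2K_S+\Delta$ is not pseudo-effective, and the intermediate Jacobian $J(X)$ is a product of Jacobians of curves.}

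\smallskip\noindent
For effective $2K_S+\Delta$, the first statement is the conjecture of V.\,Shokurov \cite{Sho}, see also \cite{Isk,Pro}. It follows that such an $X$ has generically semisimple quantum cohomology if and only if it is rational and $b_3(X)=0$, see Corollary \ref{corss}. In Theorem \ref{thmirr} we also prove that every standard conic bundle over a threefold with $\kappa$ nef is irrational. For example, every smooth divisor of bidegree $(d,2)$ in $\PP^3\times\PP^2$ with $d\ge3$ is irrational.

\smallskip
The proofs do not work on $X$ itself. We add many hyperbolic planes to the quadratic form. This does not change $\Cl(\pi)$, and the new quadric bundle has a symmetry of large order on quantum cohomology. The symmetry identifies the blocks of the base. It also forces the Euler vector field, corrected by $\kappa$, to have a zero on the Clifford summand. The weights at this zero are nonpositive, whereas a difference of two eigenvalues would have weight one. The only Gromov--Witten invariants that we compute are counts of lines in the fibers.

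\subsection{}
The use of blocks as birational invariants is due to L.\,Katzarkov, M.\,Kontsevich, T.\,Pantev and T.\,Y.\,Yu \cite{KKPY}. Our blocks are a coarse form of their atoms; see also \cite{CCKKM}. As in their theory, we rely on the decomposition theorems of H.\,Iritani for blow-ups \cite{Iri} and of Iritani and Y.\,Koto for projective bundles \cite{IK}. The degree argument for varieties with nef canonical class, recalled in Lemma \ref{lowdim}, is the model for Theorem \ref{thmB}. The invariance of $\mathcal D^b(S,\mathcal Cl_0)$ under hyperbolic extension is known from \cite{ABB,Kuz2}. For conic bundles over surfaces, $\kappa$ is the canonical class of the order $\mathcal Cl_0$ in the sense of \cite{CI}.

Shokurov's conjecture was known for $S=\PP^2$ and for Hirzebruch surfaces, by the theory of Prym varieties \cite{Bea,Sho}. It was also known when $4K_S+\Delta$ is effective, by birational rigidity \cite{Sar1,Sar2}, and for very general members of many families, by degeneration \cite{HKT}. See the survey \cite{Pro}. The relation between rationality and $\mathcal D^b(S,\mathcal Cl_0)$ was studied in \cite{BB}.

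We do not prove Dubrovin's conjecture; for its present state see \cite{LLYZ,LZZ}. Our results describe the formal decomposition of \eqref{qde}. We do not compute the Stokes matrices between the summands, and we prove no statement about derived categories.

\subsection{}
In Section \ref{sec2} we define blocks and recall their behavior under blow-ups. Hyperbolic extensions are introduced in Section \ref{sec3}, and their quantum product is studied in Section \ref{sec4}. In Section \ref{sec5} we prove the decomposition of $T(X)$, and in Section \ref{sec6} the theorem on the Clifford summand. Section \ref{sec7} contains the applications to conic bundles.

\section{Blocks of the $qDE$}\label{sec2}

\subsection{Quantum product}
Varieties are smooth, connected and projective over $\C$. For $\gamma\in H^{2d}(X)$ we write $|\gamma|=d$ and $G\gamma=d\gamma$, so that $\mu=G-\frac12\dim X$. Fix a homogeneous basis $(\phi_a)$ of $H_X$, with dual coordinates $t^a$. Let $R_X$ be the ring of formal series in the $t^a$ and in symbols $Q^d$, where $d$ runs over the effective numerical classes of curves. It is an integral domain. The big quantum product on $A_X=H_X\otimes R_X$ is defined by
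\[
(\phi_a*\phi_b,\phi_c)=\sum_{d,\,l}\frac{Q^d}{l!}\,\langle\phi_a,\phi_b,\phi_c,t,\dots,t\rangle_{0,l+3,d},\qquad t=\sum_a t^a\phi_a .
\]
An element $v=\sum v^a\phi_a\in A_X$ defines the operator $C_v=v*$ and the derivation $\partial_v=\sum v^a\partial/\partial t^a$. Derivations act on $A_X$ coefficientwise. The Euler element is
\[
E=c_1(X)+\sum_a(1-|\phi_a|)\,t^a\phi_a,\qquad U=C_E .
\]

We recall the standard consequences of the Gromov--Witten axioms. Put $\deg Q^d=c_1(X)\cdot d$ and $\deg t^a=1-|\phi_a|$. The structure constant $C_{ab}^c$ is homogeneous of degree $|\phi_a|+|\phi_b|-|\phi_c|$, and does not depend on the coordinate along $1$. For a divisor class $D$, let $\Theta_D$ be the derivation with $\Theta_DQ^d=(D\cdot d)Q^d$ and $\Theta_Dt^a=0$. Then
\begin{equation}\label{div}
\partial_DC_{ab}^c=\Theta_DC_{ab}^c .
\end{equation}
For constant vectors $v,w,x\in H_X$, the expression $\partial_v(w*x)$ is symmetric in $v,w,x$, and
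\begin{equation}\label{hom}
\partial_E(v*w)=Gv*w+v*Gw-G(v*w).
\end{equation}
Since $\partial_vE=v-Gv$, the last two properties give
\begin{equation}\label{flat}
\partial_vU=C_v+[C_v,G].
\end{equation}

\subsection{Variation of eigenvalues}
The next lemma uses only \eqref{flat}. So it remains valid after a substitution for the $Q^d$, and after passing to an algebraic closure of the field of fractions, to which the derivations extend. It is a form of the decomposition of $F$-manifolds \cite{HM}.

\begin{lemma}\label{var}
Let $e$ be an idempotent, and let $P=C_e$ have rank $r>0$. Put
\[
u=\frac1r\tr(PU),\qquad \Phi_p=\tr\big(P(U-u)^p\big),\quad p\ge1 .
\]
Then for every $v$
\begin{equation}\label{varf}
\partial_vu=\frac1r\tr(PC_v),\qquad
\partial_v\Phi_p=p\,\tr\big(P(U-u)^{p-1}(C_v-\partial_vu)\big).
\end{equation}
In particular, $\partial_eu=1$ and
\begin{equation}\label{varg}
\partial_v\Phi_p=\partial_{e*v}\Phi_p,\qquad \partial_e\Phi_p=0,\qquad \partial_E\Phi_p=p\,\Phi_p .
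\end{equation}
\end{lemma}

\begin{proof}
From $P^2=P$ we get $P(\partial_vP)P=0$ and $(1-P)(\partial_vP)(1-P)=0$. Hence $\tr((\partial_vP)M)=0$ for every $M$ commuting with $P$, and only the derivatives of $U$ and $u$ contribute. We substitute \eqref{flat}. The term $[C_v,G]$ contributes nothing, because $C_v$ commutes with $P$ and $U$.
\end{proof}

\subsection{Blocks and their types}
Let $\Bbbk$ be an algebraic closure of the field of fractions of $R_X$. The algebra $A_X\otimes\Bbbk$ is a product of local algebras. If $e_i$ are their units and $u_i$ the corresponding eigenvalues of $U$, then $\partial_{e_j}u_i=\delta_{ij}$ by \eqref{varf}. Hence
\begin{equation}\label{distinct}
u_i\neq u_j\quad\text{for } i\neq j .
\end{equation}
So the local factors are exactly the generalized eigenspaces of $U$.

\begin{defi}
The local factors of $A_X\otimes\Bbbk$ are the \emph{blocks} of $X$. The \emph{length} of a block with maximal ideal $\mathfrak n$ is the largest $l$ such that $\mathfrak n^l\neq0$.

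Two algebras over algebraically closed extensions of $\C$ have the same \emph{type} if they become isomorphic after embedding both fields, over $\C$, in a common field. We denote by $T(X)$ the sum of the types of the blocks of $X$, in the free abelian group generated by types. An element of this group is \emph{effective} if its coefficients are nonnegative.
\end{defi}

The dimension and the length of a block depend only on its type. Quantum cohomology is generically semisimple if and only if all blocks have dimension one.

Let $R'_X\subset R_X$ be the graded $\C$-subalgebra generated by the structure constants. Then $T(X)$ can be computed with any embedding of $R'_X$ in an algebraically closed field.

\subsection{Blow-ups and projective bundles}

\begin{theorem}[\cite{Iri,IK}, see also {\cite[Sections 4, 5]{KKPY}}]\label{iri}
Let $Z\subset X$ be a smooth subvariety of codimension $c\geq2$, and $V$ a vector bundle on $X$. Then
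\[
T(\Bl_ZX)=T(X)+(c-1)\,T(Z),\qquad T(\PP(V))={\rm rk}(V)\,T(X).
\]
\end{theorem}

\begin{oss}
The papers \cite{Iri,IK} construct isomorphisms of quantum $D$-modules, after a monomial substitution for the $Q^d$ and a formal invertible change of the variables $t$ preserving parity. The differential of the change of variables is an isomorphism of quantum cohomology algebras. Theorem \ref{iri} is the even part of that statement. The substitutions are injective on the rings $R'$. Indeed, an element of $R'$ has the form $\sum_dQ^de^{d\cdot t_2}P_d$, where $t_2$ is the component of $t$ in $H^2$ and the $P_d$ are polynomials in the other coordinates. The exponentials keep different classes $d$ apart, even if the $Q^d$ are identified.
\end{oss}

\begin{lemma}\label{lowdim}
If $\dim Z\le2$, then all blocks of $Z$ have length at most $\dim Z$. A surface whose blocks all have dimension one is rational.
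\end{lemma}

\begin{proof}
Suppose that $K_Z$ is nef. All variables occurring in the structure constants have nonpositive degree. Hence $C_{ab}^c=0$ unless $|\phi_c|\ge|\phi_a|+|\phi_b|$. So $A_Z\otimes\Bbbk$ is a single block, of length at most $\dim Z$.

Any other curve or surface is obtained by blowing up points from a surface with nef canonical class, or from a projective bundle over a curve or a point. Both statements now follow from Theorem \ref{iri}.
\end{proof}

\begin{cor}\label{birat}
If $X,X'$ are birational varieties of dimension $n\in\{3,4\}$, then $T(X)-T(X')$ involves only types of length at most $n-2$.
\end{cor}

\begin{proof}
Apply weak factorization \cite{AKMW}, Theorem \ref{iri} and Lemma \ref{lowdim}.
\end{proof}

\section{Quadric bundles and their hyperbolic extensions}\label{sec3}

\subsection{Quadric bundles}
Let $S$ be a variety of dimension $m$. Let $V$ be a vector bundle of rank $k+2\ge3$ on $S$, let $L$ be a line bundle, and $q\colon{\rm Sym}^2V\to L$ a nonzero quadratic form. We denote by $\PP(V)$ the bundle of lines in $V$.

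\begin{defi}
If the divisor $X=\{q=0\}\subset\PP(V)$ is smooth, then $\pi\colon X\to S$ is called a \emph{quadric bundle} of relative dimension $k$. For $k=1$ it is called a \emph{conic bundle}.
\end{defi}

We do not require $\pi$ to be flat. The general fiber is smooth, so $\det q$ defines a divisor $\Delta\subset S$. Writing $L$ also for $c_1(L)$, we have
\begin{equation}\label{disc}
\Delta=(k+2)L-2c_1(V)\quad\text{in }H^2(S).
\end{equation}
We omit $\pi^*$ from the notation. For a variety $Z$, put $p_Z(\tau)=\sum_db_{2d}(Z)\tau^d$. Define integers $a_d$ by
\begin{equation}\label{ad}
p_X(\tau)-(1+\tau+\dots+\tau^k)\,p_S(\tau)=\sum_{d=0}^{k+m}a_d\tau^d .
\end{equation}
Thus $\pi$ is standard if and only if $a_d=0$ for $d<1+k/2$.

\subsection{Hyperbolic extensions}
The \emph{hyperbolic extension} of $X$ is
\[
X_1=\{q(x)=yy'\}\subset\PP(V\oplus\OO\oplus L),
\]
where $x,y,y'$ are the components in $V,\OO,L$.

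\begin{lemma}\label{hyp}
The map $X_1\to S$ is a quadric bundle of relative dimension $k+2$ with discriminant $\Delta$, and
\[
T(X_1)=T(X)+2T(S),\qquad p_{X_1}=\tau p_X+(1+\tau^{k+2})p_S .
\]
\end{lemma}

\begin{proof}
At a point with $(y,y')\ne(0,0)$, a partial derivative of the equation in $y$ or $y'$ is nonzero. The other points lie on $X$, where $dq\neq0$. Hence $X_1$ is smooth. The determinant of the form changes by a constant factor.

Let $\Sigma=\PP(L)\subset X_1$. It is a section, of codimension $k+2$. Project from $\Sigma$. The blow-up $\Bl_\Sigma X_1$ lies in a $\PP^1$-bundle over $\PP(V\oplus\OO)$ with fiber coordinates $(s:y')$, and has the equation $s\,q(x)=yy'$. This is also the blow-up of $\PP(V\oplus\OO)$ along $X=\{y=q=0\}$, which has codimension two. Computing in both ways, we get
\begin{align*}
T(X_1)+(k+1)T(S)&=(k+3)T(S)+T(X),\\
p_{X_1}+(\tau+\dots+\tau^{k+1})p_S&=(1+\dots+\tau^{k+2})p_S+\tau p_X .\qedhere
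\end{align*}
\end{proof}

Until the end of Section \ref{sec6}, we fix an integer $j\ge m+2$. We denote by
\[
\pi\colon Y\to S,\qquad Y\subset\PP(V_j),
\]
the result of $j$ hyperbolic extensions. Its relative dimension is $N=k+2j$. By Lemma \ref{hyp},
\begin{align}
T(Y)&=T(X)+2j\,T(S),\label{TY}\\
p_Y(\tau)&=(1+\tau+\dots+\tau^N)\,p_S(\tau)+\sum_da_d\tau^{j+d}.\label{pY}
\end{align}

Let $h=c_1(\OO_Y(1))$. The form has rank at least $4$ at every point of $S$, so $Y\to S$ is flat with integral fibers. The Picard group of the generic fiber is generated by $h$. Hence $\Pic Y=\Z h\oplus\Pic S$. By adjunction,
\begin{equation}\label{c1}
c_1(Y)=Nh+c,\qquad c=c_1(S)+c_1(V_j)-L\in H^2(S,\Z).
\end{equation}

\section{Quantum product of the extension}\label{sec4}

\subsection{Novikov variables of the base}
Let $R$ be the ring of formal series in the coordinates $t^a$ of $H_Y$ and in symbols $Q^\beta$, where $\beta$ runs over the effective numerical classes of curves on $S$.

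A numerical class $d$ on $Y$ is determined by $\pi_*d$ and $c_1(Y)\cdot d$. Therefore the substitution $Q^d\mapsto Q^{\pi_*d}$ is well defined and injective on the homogeneous elements of $R_Y$ of any fixed degree. Denote it by $f\mapsto\bar f$. It turns $A=H_Y\otimes R$ into an $R$-algebra. Formulas \eqref{hom} and \eqref{flat} hold in $A$, and so does \eqref{div} for divisor classes from $S$.

\begin{lemma}\label{base}
The element $T(Y)$ is the sum of the types of the local factors of $A$ over an algebraic closure of the field of fractions of $R$.
\end{lemma}

\begin{proof}
The map $f\mapsto\bar f\,w^{\deg f}$ embeds $R'_Y$ in $R[w^{\pm1}]$. In the basis $w^{-|\phi_a|}\phi_a$, the structure constants become $\bar C_{ab}^c$.
\end{proof}

The point $Q=0$, $t=0$ will be called the \emph{origin}. Let $A_0=(H_Y,\circ)$ be the specialization of $A$ at the origin. The product $\circ$ counts curves in the fibers of $\pi$, each with weight $1$. The ring $R$ is an inverse limit of Artinian local rings. So every idempotent $e\in A_0$ lifts to a unique idempotent $\tilde e\in A$.

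For $\gamma\in H_S$ we have $\gamma\circ\phi=\gamma\phi$. Indeed, on a curve in a fiber, an insertion from $S$ can be moved to another marked point, and an invariant of nonzero degree with the insertion $1$ vanishes.

\subsection{Lines}

\begin{lemma}\label{lines}
For $\phi\in H_Y$ we have
\begin{equation}\label{hcirc}
h\circ\phi=h\phi+\pi_*(h\phi)+(h+L)\,\pi_*\phi .
\end{equation}
\end{lemma}

\begin{proof}
Curves in the fibers have numerical classes $i\ell$, where $\ell$ is a line. The class $i\ell$ contributes in degree $|\phi|+1-iN$. This is negative for $i\geq2$, because $\dim Y+1=N+m+1<2N$. Since $h\cdot\ell=1$, the class $\ell$ contributes the correspondence ${\rm ev}_*[\overline{\mathcal M}_{0,2}(Y,\ell)]^{\rm vir}$, of dimension $2N+m-1$.

This cycle is supported on the divisor $Z\subset Y\times_SY$ of pairs of orthogonal vectors, whose class is $h_1+h_2+L$. The fibers of $Y\times_SY\to S$ are integral and are not contained in $Z$. So $Z$ is flat over $S$. Its general fiber is integral, since the tangent hyperplane sections of a smooth quadric of dimension $N\ge3$ are integral. Hence $Z$ is integral, of dimension $2N+m-1$.

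A general point of $Z$ is a pair of distinct points on a unique line in a smooth fiber. The restriction of $T_Y$ to this line has no $H^1$. Hence the cycle equals $[Z]$. The cycle $[Y\times_SY]$ acts as $\pi^*\pi_*$, and \eqref{hcirc} follows.
\end{proof}

For $\lambda\in\C$, let $e_\lambda\in A_0$ be the idempotent of the generalized $\lambda$-eigenspace of $h\,\circ$. It is a polynomial in $h$ with respect to $\circ$.

\begin{lemma}\label{idem}
The component of $\pi_*e_\lambda$ in $H^0(S)$ equals $\frac1{2N}$ if $\lambda^N=4$, and equals $-\frac12$ if $\lambda=0$. In both cases the map $H_S\to e_\lambda A_0$, $\gamma\mapsto\gamma e_\lambda$, is injective.
\end{lemma}

\begin{proof}
Let $F$ be a smooth fiber. By \eqref{hcirc}, restriction to $F$ intertwines $h\,\circ$ with the operator
\[
x(\phi)=h\phi+\int_Fh\phi+h\int_F\phi .
\]
We have $x^i(1)=h^i$ for $i<N$, then $x^N(1)=2\,\pt+2$ and $x^{N+1}(1)=4h$. So $e_\lambda|_F$ is obtained by applying to $1$ the corresponding idempotent of $\C[x]/(x^{N+1}-4x)$. This idempotent is $\frac1N\sum_{i=1}^N(x/\lambda)^i$ for $\lambda^N=4$, and $1-x^N/4$ for $\lambda=0$. Integration over $F$ gives the two numbers.

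Thus $\pi_*e_\lambda$ is invertible in $H_S$. The injectivity follows from $\pi_*(\gamma e_\lambda)=\gamma\,\pi_*e_\lambda$.
\end{proof}

\subsection{Cyclic symmetry}\label{sym}
Let $\zeta=\exp(2\pi\sqrt{-1}/N)$. Define an automorphism $\sigma$ of $R$, and extend it to $A$, by the formulas
\[
\sigma(Q^\beta)=\zeta^{c\cdot\beta}Q^\beta,\qquad \sigma(t^a)=\zeta^{1-|\phi_a|}t^a,\qquad \sigma(\phi_a)=\zeta^{|\phi_a|}\phi_a .
\]
By \eqref{c1} we have $c_1(Y)\cdot d\equiv c\cdot\pi_*d \pmod N$. Hence $\sigma$ multiplies $\bar C_{ab}^c$ by $\zeta^{|\phi_a|+|\phi_b|-|\phi_c|}$. So $\sigma$ is a ring automorphism of $A$, semilinear over $R$.

On $A_0$ it defines the grading by cohomological degree modulo $N$. Since $\sigma(h)=\zeta h$, we have
\begin{equation}\label{perm}
\sigma(e_\lambda)=e_{\lambda/\zeta},\qquad \sigma(\tilde e_\lambda)=\tilde e_{\lambda/\zeta}.
\end{equation}

\section{Blocks of the base}\label{sec5}

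Put
\[
b=\dim H_S,\qquad r=\dim H_X-kb .
\]
By \eqref{ad} and \eqref{pY}, $\dim H_Y=Nb+r$. For a direct factor $A'$ of $A$, we denote by $T(A')$ the sum of the types of its local factors, as in Lemma \ref{base}.

\begin{theorem}\label{thmA}
Let $\pi\colon X\to S$ be a quadric bundle of relative dimension $k$. Then the element
\[
\Cl(\pi):=T(X)-k\,T(S)
\]
is effective. For all sufficiently large $j$ we have
\[
\Cl(\pi)=T(\tilde e_0A),\qquad 1=e_0+\sum_{\lambda^N=4}e_\lambda,\qquad T(\tilde e_\lambda A)=T(S)\ \text{ if }\ \lambda^N=4 .
\]
\end{theorem}

\begin{proof}
The automorphism $\sigma$ of $R$ extends to the algebraic closure of its field of fractions. By \eqref{perm}, the $N$ factors $\tilde e_\lambda A$ with $\lambda^N=4$ therefore have the same sum of types. Denote it by $\alpha$, and denote by $\delta$ the sum of types of the complementary factor. By Lemma \ref{idem}, the total dimension of $\alpha$ is at least $b$. Hence the total dimension of $\delta$ is at most $r$.

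By Lemma \ref{base} and \eqref{TY}, we have $N\alpha+\delta=T(X)+(N-k)T(S)$, that is,
\[
N\big(\alpha-T(S)\big)=T(X)-k\,T(S)-\delta .
\]
The coefficients on the right are bounded independently of $j$. The coefficients on the left are divisible by $N$. For large $j$ both sides vanish. So $\alpha=T(S)$, and $\Cl(\pi)=\delta$ is effective.

By \eqref{perm}, the nonzero eigenvalues of $h\,\circ$ form orbits of size $N$. The complementary factor has dimension $r$. For $N>r$ it contains no such orbit, and so it equals $\tilde e_0A$.
\end{proof}

\section{The Clifford summand}\label{sec6}

We take $j$ as in Theorem \ref{thmA}, and write $e=e_0$.

\subsection{The algebra at the origin}

\begin{lemma}\label{struct}
We have
\[
eA_0=H_S\,e\ \oplus\ \bigoplus_{d=0}^{k+m}M_d,\qquad M_d\subset H^{2(j+d)}(Y),\qquad\dim M_d=a_d .
\]
\end{lemma}

\begin{proof}
The factor $eA_0$ is $\sigma$-invariant, and so it is graded modulo $N$. Its complement is a sum of $N$ spaces of dimension $b$, cyclically permuted by $\sigma$. Hence the complement has dimension $b$ in every degree modulo $N$. Its Poincar\'e polynomial is congruent to $(1+\dots+\tau^{N-1})p_S$ modulo $\tau^N-1$.

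By \eqref{pY}, the Poincar\'e polynomial of $eA_0$ is congruent to $p_S+\sum_da_d\tau^{j+d}$. The exponents in the first term lie in $[0,m]$. The exponents $j+d$ lie strictly between $m$ and $N$. By Lemma \ref{idem}, the part of $eA_0$ in degrees $0,\dots,m$ modulo $N$ is $H_S\,e$. Since $\dim Y=N+m$, a class of degree $j+d$ modulo $N$ lies in $H^{2(j+d)}(Y)$.
\end{proof}

\begin{lemma}\label{kappa}
We have
\[
e\circ Ge=\frac N2\,e,\qquad c_1(Y)\circ e=-\kappa\,e .
\]
\end{lemma}

\begin{proof}
The idempotent $e$ has degree $0$ modulo $N$, so it lies in $H^0(Y)\oplus H^{2N}(Y)$. By the proof of Lemma \ref{idem}, $e|_F=(1-\pt)/2$. Thus
\[
e=\tfrac12+\varepsilon,\qquad \varepsilon\in H^{2N}(Y),\qquad\pi_*\varepsilon=-\tfrac12 .
\]
Hence $Ge=N\varepsilon=N(e-\frac12)$. This gives the first identity.

The element $h\circ e\in eA_0$ has degree $1$ modulo $N$. By Lemma \ref{struct}, $h\circ e=De$ for some $D\in H^2(S)$. We compare this with \eqref{hcirc}. In degree $N+1$ we get $h\varepsilon=D\varepsilon$, and so $\pi_*(h\varepsilon)=-D/2$. In degree $1$ we get
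\[
\frac h2-\frac D2-\frac{h+L}2=\frac D2 .
\]
Hence $D=-L/2$. By \eqref{c1}, and by \eqref{disc} for $Y$,
\[
c_1(Y)\circ e=\Big(c_1(S)+c_1(V_j)-\frac{N+2}2L\Big)e=\Big(c_1(S)-\frac\Delta2\Big)e .\qedhere
\]
\end{proof}

\subsection{The corrected Euler vector field}
Let $u,\Phi_p\in R$ be the series attached in Lemma \ref{var} to the idempotent $\tilde e$. Define
\[
W=\tilde e*(E+\kappa-u)\in A .
\]
By Lemma \ref{kappa}, at the origin $U$ acts on $eA_0$ as the nilpotent operator $-\kappa$. Hence both $u$ and $W$ vanish at the origin. Let
\[
\Lambda\colon H_Y\to H_Y,\qquad \Lambda(v)=\partial_vW\big|_{Q=0,\,t=0},
\]
be the linear part of $W$.

\begin{lemma}\label{weights}
Every eigenvalue of $\Lambda$ is a nonpositive integer, or equals $1+k/2-d$ for some $d$ with $a_d\neq0$. In particular, if $\pi$ is standard, then all eigenvalues are real and nonpositive.
\end{lemma}

\begin{proof}
All derivatives below are taken at the origin. Since $W=\tilde e*W$ and $W$ vanishes there, the image of $\Lambda$ lies in $eA_0$. It is enough to compute $\Lambda(v)=e\circ\Lambda(v)$ for $v\in eA_0$.

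Put $y=c_1(Y)+\kappa$. By Lemma \ref{kappa}, $e\circ y=0$. Regarding $e,v,y$ as constant vectors, we have
\[
\Lambda(v)=(\partial_v\tilde e)\circ y+\partial_v(e*y)+e\circ(v-Gv-\partial_vu).
\]
The first term disappears after multiplication by $e$. By symmetry, the second term equals $\partial_y(v*e)$. By \eqref{div}, the derivative along $\kappa$ vanishes at $Q=0$. So by \eqref{hom} the second term equals
\[
Gv\circ e+v\circ Ge-Gv .
\]
Its product with $e$ is $v\circ Ge=\frac N2v$, by Lemma \ref{kappa}. Therefore
\begin{equation}\label{Lambda}
\Lambda(v)=\Big(1+\frac N2\Big)v-e\circ Gv-(\partial_vu)\,e .
\end{equation}

For homogeneous $\gamma\in H_S$ we have $e\circ G(\gamma e)=(|\gamma|+\frac N2)\gamma e$. Since $\partial_eu=1$, formula \eqref{Lambda} gives $\Lambda(e)=0$. Modulo $\C e$ it gives
\[
\Lambda(\gamma e)\equiv(1-|\gamma|)\,\gamma e\quad\text{for }|\gamma|\ge1,\qquad
\Lambda(v)\equiv\Big(1+\frac N2-j-d\Big)v\quad\text{for }v\in M_d .
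\]
As $N/2-j=k/2$, the statement follows from Lemma \ref{struct}.
\end{proof}

\subsection{The Clifford summand as a single block}

\begin{theorem}\label{thmB}
Let $\pi\colon X\to S$ be a standard quadric bundle of relative dimension $k$, such that $\kappa=K_S+\frac12\Delta$ is nef. Then $\Cl(\pi)$ is the type of a single block. This block has dimension $\dim H_X-k\dim H_S$, and length at least $\dim S$.
\end{theorem}

\begin{proof}
The derivation $\partial_\kappa-\Theta_\kappa$ annihilates the structure constants and the coefficients of $E$. So it is a derivation of the algebra $A$, and it annihilates $\tilde e$, $u$ and $\Phi_p$. Together with \eqref{varg}, this gives
\begin{equation}\label{eigen}
\partial_W\Phi_p=p\,\Phi_p+\Theta_\kappa\Phi_p .
\end{equation}

Suppose that $\Phi_p\neq0$ for some $p\ge1$. Fix an ample class $\omega$ on $S$. Among the $\beta$ for which the coefficient of $Q^\beta$ in $\Phi_p$ is nonzero, choose one with $\omega\cdot\beta$ minimal. Let $g(t)$ be the nonzero homogeneous part of lowest order of this coefficient, in the ordinary degree in $t$. Since $W$ vanishes at the origin, equation \eqref{eigen} gives
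\[
\partial_{\Lambda(t)}\,g=(p+\kappa\cdot\beta)\,g .
\]
The eigenvalues of the linear vector field $\partial_{\Lambda(t)}$ on homogeneous polynomials are sums of eigenvalues of $\Lambda$. They are nonpositive by Lemma \ref{weights}. But $p+\kappa\cdot\beta>0$, because $\kappa$ is nef. This is a contradiction.

Hence $\Phi_p=0$ for all $p\geq1$, and $U-u$ is nilpotent on $\tilde eA$. The proof of \eqref{distinct} applies to $A$. It shows that $\tilde eA$ has only one local factor over the algebraic closure. By Theorem \ref{thmA}, $\Cl(\pi)$ is a single block, of dimension $r$.

The element
\[
\eta=\tilde e*\omega-\frac1r\tr(C_{\tilde e*\omega})\,\tilde e
\]
has trace zero, so it lies in the maximal ideal of this block. At the origin $\eta^m$ specializes to $\omega^me$, which is nonzero by Lemma \ref{idem}. Hence the length is at least $m$.
\end{proof}

\section{Rationality and semisimplicity of conic bundles}\label{sec7}

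\subsection{Conic bundles with $\kappa$ nef}

\begin{theorem}\label{thmirr}
Let $X\to S$ be a standard conic bundle with $\kappa$ nef, and let $n=\dim X$ be $3$ or $4$. Then $X$ is not birational to any product $Z\times\PP^2$. In particular, $X$ is not rational.
\end{theorem}

\begin{proof}
We may assume that $Z$ is smooth and projective. By Theorem \ref{iri} and Lemma \ref{lowdim}, all blocks of $Z\times\PP^2$ have length at most $n-2$. By Corollary \ref{birat}, the same holds for every variety birational to $Z\times\PP^2$. By Theorem \ref{thmB}, $X$ has a block of length at least $n-1$.
\end{proof}

\begin{es}
A smooth divisor of bidegree $(d,2)$ in $\PP^3\times\PP^2$, with $d\geq1$, is a conic bundle over $\PP^3$. It is standard by the Lefschetz theorem, and $\deg\Delta=3d$. Hence it is irrational for $d\ge3$. For $d=3$ it is a Fano fourfold.
\end{es}

\subsection{Conic bundles over surfaces}
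From now on $S$ is a surface, and standard conic bundles are assumed to be flat, as is customary. We use the following classical results, all reviewed in \cite{Pro}.

\begin{enumerate}
\item[(a)] (\cite{AM,Sar2}.) The discriminant $\Delta$ of a standard conic bundle is a reduced nodal curve. The lines in the fibers define a nontrivial double cover of the normalization of each component of $\Delta$. This cover is branched exactly over the nodes of $\Delta$. If $S$ is rational, then every nodal curve with such covers arises from a standard conic bundle, which is unique up to birational equivalence over $S$.

\item[(b)] (\cite{CG}.) Blowing up a smooth curve $C$ in a threefold multiplies the intermediate Jacobian by $J(C)$, and blowing up a point does not change it. Here we consider rationally connected threefolds, whose intermediate Jacobians are principally polarized. The property of $J(X)$ to be a product of Jacobians of curves, possibly empty, is birationally invariant.

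\item[(c)] (\cite{Bea,Sho}.) A standard conic bundle $X$ over $\PP^2$ or over a Hirzebruch surface is rational if $J(X)$ is a product of Jacobians of curves.
\end{enumerate}

The next lemma is the minimal model program for the pair $(S,\frac12\Delta)$, cf.\ \cite{CI,Pro}. We include a proof.

\begin{lemma}\label{mmp}
Let $X\to S$ be a standard conic bundle over a rational surface. Then $X$ is birational to a standard conic bundle $X'\to S'$ with the following property. If $\kappa$ is pseudo-effective, then $\kappa'=K_{S'}+\frac12\Delta'$ is nef. Otherwise $S'$ is $\PP^2$ or a Hirzebruch surface.
\end{lemma}

\begin{proof}
Let $C$ be an irreducible curve with $\kappa\cdot C<0$ and $C^2<0$. If $C\not\subset\Delta$, then $K_S\cdot C<0$. So $C$ is a $(-1)$-curve, and $\Delta\cdot C\le1$.

Let $C\subset\Delta$, and put $\nu=(\Delta-C)\cdot C$. Then
\[
0>\kappa\cdot C=2p_a(C)-2-\tfrac12C^2+\tfrac12\nu .
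\]
Hence $C\cong\PP^1$. A nontrivial double cover of $\PP^1$ has at least two branch points, so $\nu\ge2$ by (a). The inequality now forces $C^2=-1$ and $\nu=2$.

In both cases we contract $C$ by a morphism $f\colon S\to S_1$. In the first case $\Delta$ maps isomorphically onto its image. In the second case the two branches meeting $C$ become the branches of a node, and their covers are branched there. By (a), we get a standard conic bundle over $S_1$ with discriminant $f_*\Delta$. Its generic fiber has the same residues along all curves of $S_1$ as the generic fiber of $X$. Since $S_1$ has trivial Brauer group, the two conics are isomorphic.

We have $\kappa=f^*\kappa_1+sC$ with $s>0$. So $\kappa_1$ is pseudo-effective if and only if $\kappa$ is. After finitely many steps we reach $X'\to S'$ with no curves $C$ as above.

A pseudo-effective class is nonnegative on irreducible curves of nonnegative square. So if $\kappa'$ is pseudo-effective, it is nef. Otherwise the cone theorem for the klt pair $(S',\frac12\Delta')$ gives a $\kappa'$-negative extremal contraction, which is not birational. Hence $S'$ is $\PP^2$ or a Hirzebruch surface.
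\end{proof}

\subsection{Shokurov's conjecture}

\begin{theorem}\label{thmC}
Let $X\to S$ be a standard conic bundle over a surface. If $2K_S+\Delta$ is pseudo-effective, in particular if $|2K_S+\Delta|\neq\emptyset$, then $X$ is not rational.
\end{theorem}

\begin{proof}
If $X$ is rational, then $S$ is unirational, hence rational. By Lemma \ref{mmp} we may assume that $\kappa$ is nef. This contradicts Theorem \ref{thmirr}.
\end{proof}

\begin{theorem}\label{thmD}
A standard conic bundle $X\to S$ over a surface is rational if and only if $S$ is rational, $2K_S+\Delta$ is not pseudo-effective, and $J(X)$ is a product of Jacobians of curves.
\end{theorem}

\begin{proof}
The conditions are necessary by Theorem \ref{thmC} and (b). They are sufficient by Lemma \ref{mmp}, (b) and (c).
\end{proof}

\subsection{Semisimplicity}

\begin{cor}\label{corss}
Let $X\to S$ be a standard conic bundle over a surface. The big quantum cohomology of $X$ is generically semisimple if and only if $X$ is rational and $b_3(X)=0$.
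\end{cor}

\begin{proof}
Suppose that all blocks of $X$ have dimension one. Then $b_3(X)=0$, since semisimplicity excludes odd cohomology \cite{HMT}. The surface $S$ is rational by Theorem \ref{thmA} and Lemma \ref{lowdim}. If $\kappa$ were pseudo-effective, then $X$ would have a block of length at least $2$, by Lemma \ref{mmp}, Theorem \ref{thmB} and Corollary \ref{birat}. So $X$ is rational by Theorem \ref{thmD}.

Conversely, factor a birational map $\PP^3\dashrightarrow X$ into blow-ups and blow-downs. Let $C_i$ be the curves of positive genus that are blown up, and $C'_i$ those that are centers of blow-downs. Since $J(X)=0$, we have $\prod J(C_i)\cong\prod J(C_i')$ by (b). Jacobians are indecomposable, so the two lists have the same number of curves. Each of these curves has one block, of type $\C[x]/(x^2)$. By Theorem \ref{iri} their contributions to $T(X)$ cancel. Only blocks of dimension one remain.
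\end{proof}

\begin{es}
Let $S$ be a rational elliptic surface with a double fiber, and $\Delta\in|-2K_S|$ a smooth fiber. By (a), a nontrivial \'etale double cover of $\Delta$ defines a standard conic bundle $X\to S$, with $\kappa=0$.

The classical obstructions to rationality do not apply to $X$. The intermediate Jacobian is zero. The Artin--Mumford invariant vanishes, since $\Delta$ is connected. The class $4K_S+\Delta=2K_S$ is not effective. Nevertheless $X$ is irrational by Theorem \ref{thmC}. By Theorems \ref{thmA} and \ref{thmB}, it has twelve blocks of dimension one and one block of dimension twelve.

Dubrovin's conjecture therefore predicts that $\mathcal D^b(X)$ has no full exceptional collection. We do not know whether this is true.
\end{es}

\end{document}
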